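\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathsf{u}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\QMA}{\mathsf{QMA}}
\DeclareMathOperator{\unsat}{unsat}
\DeclareMathOperator{\rows}{rows}
\DeclareMathOperator{\cols}{cols}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{A Quantum PCP Theorem with Combinatorial Soundness}
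\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for bounded-degree systems of local projectors on qubits it is $\PSPACE$-hard, and hence $\QMA$-hard, under randomized reductions to decide whether some state satisfies all the terms or every state violates a constant fraction of them. This establishes the combinatorial form of the quantum PCP conjecture, though not the form with an energy gap. We also obtain frustration-free Hamiltonians for which every state satisfying almost all terms has superpolynomial circuit complexity, unless $\PSPACE\subseteq\mathsf{PP}/\mathrm{poly}$.
\end{abstract}

\section*{Introduction}

By the PCP theorem, it is $\mathsf{NP}$-hard to tell a satisfiable system of local constraints from one in which every assignment violates a constant fraction of the constraints. The quantum counterpart of such a system is a local Hamiltonian $H=h_1+\dots+h_m$ on qubits. We call $H$ \emph{$\omega$-limited} if each $h_i$ is a projector on at most $\omega$ qubits and each qubit occurs in at most $\omega$ terms. A state $\psi$ \emph{satisfies} $h_i$ if $h_i\psi=0$. The failure of $H$ to be satisfiable can be measured by its \emph{ground energy density} or by its \emph{combinatorial gap}:
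\[
e(H):=\min_{\|\psi\|=1}\frac1m\langle\psi,H\psi\rangle,\qquad
\unsat(H):=\min_{\psi\ne0}\frac1m\bigl|\{i: h_i\psi\neq0\}\bigr|.
\]
The two agree for classical constraints. In general $e(H)\le\unsat(H)$, and both vanish exactly when $H$ is \emph{frustration-free}. The quantum PCP conjecture~\cite{AAV} states that estimating $e(H)$ to within a constant is $\QMA$-hard. By its \emph{combinatorial form} we mean the statement that distinguishing $\unsat(H)=0$ from $\unsat(H)\ge\eps$ is hard for $\QMA$, or at least for its one-sided version $\QMA_1$.

The quantum PCP conjecture has been a main motivation for the study of quantum LDPC codes. Panteleev and Kalachev~\cite{PK} constructed asymptotically good quantum LDPC codes and locally testable classical codes, the latter independently of~\cite{DELLM}. This led to the NLTS theorem~\cite{NLTS} and recently to good quantum locally testable codes~\cite{GJ1,CHLT,BLN}. These results concern fixed families of Hamiltonians and do not give hardness.

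Recent approaches to hardness go through fault tolerance. Anshu, Breuckmann and Nguyen~\cite{ABN} map a circuit to a Hamiltonian so that states satisfying most of the terms encode runs of the circuit with adversarial faults. Breuckmann, Golowich and Vazirani~\cite{BGV} protect circuits against an $n^{-o(1)}$ fraction of such faults per layer. Bafna, Nguyen and Zhang~\cite{BNZ} study gap amplification with combinatorial soundness. To our knowledge, for constant locality on qubits, a constant combinatorial gap was known only to be $\mathsf{NP}$-hard, and $\QMA_1$-hardness was known only for an inverse polynomial gap. We obtain a constant gap, and in doing so determine the complexity of the problem.

\begin{theorem}\label{th:pcp}
There are constants $\omega$ and $\eps>0$ with the following property. For every language $\cL\in\PSPACE$, a randomized polynomial-time algorithm maps each input $w$ to an $\omega$-limited Hamiltonian $H$ with rational entries such that
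\begin{enumerate}
\item if $w\in\cL$, then $\unsat(H)=0$;
\item if $w\notin\cL$, then $\unsat(H)\ge\eps$ with probability at least $1-2^{-|w|}$.
\end{enumerate}
\end{theorem}

The class $\PSPACE$ cannot be enlarged. Frustration-freeness is the singularity of an exponentially large explicit matrix, and this can be decided in polynomial space.

Our second result concerns the states themselves. For states satisfying most of the terms, the combinatorial NLTS theorem~\cite{AB} gives a lower bound on circuit depth, and~\cite{NLTS} gives a logarithmic depth bound for all low-energy states. A conditional superpolynomial bound on circuit size was known for ground states with a small fraction of corrupted qudits~\cite{NVY}. We prove one for all states that satisfy most of the terms.

\begin{theorem}\label{th:states}
There are constants $\omega$, $\eps>0$ and a family of frustration-free $\omega$-limited Hamiltonians, constructible in randomized polynomial time, with the following property. If polynomial-size quantum circuits, with ancillas, prepare for each member of the family a state that satisfies a $1-\eps$ fraction of its terms, then $\PSPACE\subseteq\mathsf{PP}/\mathrm{poly}$.
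\end{theorem}

\begin{remark}
Theorem~\ref{th:pcp} does not prove the quantum PCP conjecture, because the violated terms may have exponentially small energy. Even the bound $e(H)\ge1/\mathrm{poly}$ in item~2 would give $\PSPACE\subseteq\QMA/\mathrm{poly}$. For $\QMA_1$ the two guarantees can be combined. Given a quantum SAT instance $H_0$ with the usual promise, apply Theorem~\ref{th:pcp} to the question whether $H_0$ is frustration-free, with enough padding that $H$ has more terms than $H_0$, and place $H$ beside $H_0$. No-instances then have $e\ge1/\mathrm{poly}$ and $\unsat\ge\eps/2$.
\end{remark}

Our Hamiltonians come from graphs on classical configurations. A term forbids some local patterns, and requires the amplitudes of two configurations related by a local move to be equal up to a prescribed sign. A connected component supports a ground state exactly when it has no forbidden configuration and no cycle of sign $-1$. Graphs of this kind are the usual source of $\PSPACE$-hardness at exponentially small precision~\cite{FL}. The new requirement is that, for $w\notin\cL$, a negative cycle can be reached from every configuration after an adversary has deleted a constant fraction of the terms. The PCP theorems for reconfiguration~\cite{HO,KM} make the separation between components robust, whereas we also need robust connectivity.

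We simulate a machine whose registers hold words of a locally testable code. The code lives on a square complex of Rungtanapirom, Stix and Vdovina~\cite{RSV}. Codes on such complexes were used in~\cite{GJ1,CHLT,BLN}. Determinantal codewords are due to Li, Li, Han and Liu~\cite{LLHL}, and symmetric locally testable codes built from them are due to Gay and Jeronimo~\cite{GJ2}. We need only a simple variant of polynomial dimension, which we construct from scratch. The signs come from a lifted product complex, whose negative cycles become available only when the machine halts.

To work around deleted terms we allow errors and pay for them from a fixed budget, distributed by a flow. The main difficulty is that the adversary may start us in a configuration where the budget is spent and the flow is jammed. Local minimality, the main tool of~\cite{PK}, gives many moves that would reduce the number of errors. A separate argument, using the commuting left and right actions of a group, shows that local moves can always unjam the flow.

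\section{Preliminaries}

\subsection{Expander graphs}

Let $F=\F_Q$ with $Q=2^\nu$, let $\zeta$ be a primitive element of $F$, and put $G:=\mathrm{SL}_2(F)$ and $N:=|G|$. The elements of $G$ are called \emph{sites}. The parameter $\nu$ ranges over the large multiples of a constant, so that $F$ contains the finitely many fixed fields used below.

Let $q$ be a power of $2$ with $\F_{q^2}\subseteq F$. For $\alpha\in\F_{q^2}^\times$ put
\[
A_\alpha(t):=\begin{pmatrix}1&\alpha\\ \alpha^qt&1\end{pmatrix},\qquad
a_\alpha:=(1+\alpha^{q+1}\zeta)^{-1/2}A_\alpha(\zeta)\in G .
\]
Each $a_\alpha$ is an involution. For $\tau\in\F_q^\times$ we call $S_{q,\tau}:=\{a_\alpha:\alpha^{q+1}=\tau\}$ a \emph{Morgenstern set}. By~\cite[Theorem~5.13]{Mor}, its Cayley graph on $G$ is connected and $(q+1)$-regular, and all its eigenvalues other than $q+1$ have absolute value at most $2\sqrt q$. The theorem is stated for $\tau=1$, with any generator of $F$ over $\F_q$ in place of $\zeta$. Conjugation by a diagonal matrix reduces our case to that one, with the generator $\tau\zeta$.

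Thus, for $S=S_{q,\tau}$ and $\lambda(S):=2\sqrt q/(q+1)$, every $\phi\colon G\to\mathbb R$ satisfies
\begin{equation}\label{eq:mix}
\Ex_g\bigl(\Ex_{s\in S}\,\phi(sg)-\Ex\phi\bigr)^2\le\lambda(S)^2\,\Ex\phi^2 .
\end{equation}
The same holds with $gs$ in place of $sg$.

\subsection{Square complexes with local codes}

Our square complexes have vertex set $G\times\{00,10,01,11\}$, so each site has one vertex of each \emph{type}. Horizontal edges join types $0j$ and $1j$, and vertical edges join types $i0$ and $i1$. Each of these four bipartite graphs is the double cover of the Cayley graph of a Morgenstern set of size $\Delta=q+1$. A square has one corner of each type. A horizontal edge and a vertical edge with a common end lie on exactly one square. Hence the squares at a vertex form a $\Delta\times\Delta$ matrix, whose rows are the horizontal edges and whose columns are the vertical edges.

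Each edge $e$ carries a linear code $C_e$, over a field of characteristic $2$, with coordinates indexed by the squares containing $e$. For a vertex $v$, let $C_v$ be the space of matrices at $v$ whose rows and columns all lie in their codes. This gives a cochain complex
\[
\cC^0=\bigoplus_vC_v\xrightarrow{\ \delta\ }\cC^1=\bigoplus_eC_e\xrightarrow{\ \delta\ }\cC^2,
\]
where $\cC^2$ is the space of functions on squares. The first map adds the restrictions to an edge from its two ends. The second adds the four values that the edges of a square assign to it. The weight $|\cdot|$ of a cochain is its number of nonzero vertices, edges or squares. The \emph{global code} $Z:=\ker(\cC^0\to\cC^1)$ can be identified with the space of functions on squares whose restriction to each edge $e$ lies in $C_e$.

\begin{definition}
The complex is \emph{$\kappa$-product-expanding} if the following holds at every vertex $v$. For any matrices $x,x'$ such that the rows of $x$ and the columns of $x'$ lie in their codes, there is $c\in C_v$ with
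\[
\kappa\Delta\bigl(\rows(x-c)+\cols(x'-c)\bigr)\le|x-x'| .
\]
Here $\rows$ and $\cols$ count the nonzero rows and columns.
\end{definition}

Taking $x'=0$ and $x$ with one nonzero row shows that each $C_e$ then has distance at least $\kappa\Delta$.

\subsection{Lifted product}\label{sc:lp}

Kalachev and Panteleev~\cite[Theorem~1]{KP} showed that two random codes of rate bounded away from $1$ are product-expanding with high probability, with a constant independent of the length. So there is $\kappa\in(0,1/8]$ such that, for all large $\Delta$, some pair of binary codes of length $\Delta$ and rate at least $7/8$ satisfies the inequality above when used as the row code and the column code. We fix $\kappa$, a large $q$ with $\kappa\Delta\ge8\sqrt q$, and such a pair.

The complex $\cX$ has the squares $(g,00),(ag,10),(gb,01),(agb,11)$, where $g\in G$ and $a,b\in S_{q,1}$. The squares at a horizontal edge are indexed by $b$ and carry the first code. Those at a vertical edge are indexed by $a$ and carry the second. This is the lifted product geometry of~\cite{PK}, with coefficients as in~\cite{DELLM,DHLV}. There are $N\Delta^2$ squares and $4N\Delta$ edges, so $\dim Z(\cX)\ge N\Delta^2/2\ge N$.

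Fix a small constant $\eps_0>0$. A linear functional $\chi\colon\cC^0(\cX)\to\F_2$ is \emph{remote} if, for every set of at most $\eps_0N$ sites, some $x\in Z(\cX)$ vanishes at these sites and has $\chi(x)=1$. The codewords vanishing on such a set form a space of dimension at least $N-4\Delta^2\eps_0N\ge N/2$. By a union bound, a uniformly random $\chi$ is remote with probability at least $1-2^{-N/4}$. This is our only use of randomness.

\subsection{Codes with a large symmetry}

Put $K:=\F_{q^2}$ and $n_0:=[F:K]$, and fix $\tau\in\F_q\setminus\{0,1\}$. In this subsection $\alpha^{q+1}=1$ and $\beta^{q+1}=\tau$. The product $A_\alpha A_\beta$ determines, and is determined by, the elements $s=\alpha+\beta\neq0$ and $\alpha\beta^q=s\beta^q+\tau$. Hence the products $a_\alpha a_\beta$ are distinct, and
\[
A_\alpha A_\beta=A_{\beta'}A_{\alpha'},\qquad\text{where }\ \alpha'=\alpha^qs^{1-q},\quad\beta'=\beta^qs^{1-q}.
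\]
The elements $\alpha',\beta'$ have the same norms as $\alpha,\beta$. So $S_{q,1}S_{q,\tau}=S_{q,\tau}S_{q,1}$, with unique factorization.

Take the horizontal edges $\{(g,1j),(a_\alpha g,0j)\}$ and the vertical edges $\{(g,i1),(a_\beta g,i0)\}$. The squares are the $4$-cycles with one vertex of each type. Two edges at a vertex with labels $a\in S_{q,1}$, $b\in S_{q,\tau}$ are completed to a square by the labels $a_1,b_1$ with $b_1a=a_1b$. This equation is equivalent to $a_1b_1=ba$, so it has exactly one solution.

For $j\ge0$ let
\[
P_j:=\{(f_1,f_2)\in K[t]^2:\ 2\deg f_1\le j,\ \ 2\deg f_2<j\},
\]
a space of row vectors of dimension $j+1$. Let $0\le k\le n_0/2$, let $f^{(0)},\dots,f^{(k)}$ be the monomial basis of $P_k$, and put
\[
\Lambda(g):=f^{(0)}(\zeta)g\wedge\dots\wedge f^{(k)}(\zeta)g\in{\textstyle\bigwedge_K^{k+1}}F^2 .
\]
To a square with corner $(g,00)$ assign the vector $\Lambda(g)$. The code $C_e$ consists of the words obtained by applying one $K$-linear functional to the vectors of all squares at $e$. Denote the complex by $\cY_k$ and its global code by $Z_k$. A codeword is constant on the squares at each vertex $(g,00)$, so we may regard it as a function $G\to K$. Every linear functional of $\Lambda(g)$ is a codeword.

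Right multiplication by $\diag(\zeta,\zeta^{-1})$ preserves the complex and its codes, since it is $K$-linear on $F^2$. It induces an operator $T$ on $\cC^0$ that preserves $Z_k$ and satisfies $T^{Q-1}=1$.

\begin{lemma}\label{lm:Y}
The complex $\cY_k$ is $1/8$-product-expanding. The minimal polynomial of $T$ on $Z_k$ over $\F_2$ has degree at least $\binom{n_0}{k+1}$.
\end{lemma}
\begin{proof}
Put $\pi_\alpha(f):=\alpha f_1(1)+f_2(1)$ and $\pi_\beta(f):=\beta f_1(1/\tau)+f_2(1/\tau)$. Direct substitution and a count of dimensions give
\[
P_kA_\alpha=P_{k+1}\cap\ker\pi_\alpha,\qquad P_kA_\beta=P_{k+1}\cap\ker\pi_\beta,\qquad
P_kA_\alpha A_\beta=P_{k+2}\cap\ker\pi_{\alpha'}\cap\ker\pi_\beta .
\]
At a vertex of type $10$, $01$ or $11$ respectively, the vectors of the squares are Pl\"ucker vectors of the images of these subspaces under one injective $K$-linear map. The Pl\"ucker vector of a subspace corresponds, under a fixed linear isomorphism and up to a scalar, to the exterior product of its defining functionals. So, up to nonzero scalars, the vectors are affine in $\alpha$, affine in $\beta$, or affine in each of $\alpha'$ and $\beta$. At a vertex of type $00$ they are constant.

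Distinct hyperplanes have independent Pl\"ucker vectors, so the edges that do not meet type $00$ have codes of dimension $2$. Thus, after rescaling the entries of the matrix at any vertex, all rows have the same code. It consists either of the constants or of all affine functions on $\Delta$ distinct points. The same is true of the columns.

Let $x,x'$ differ in a fraction $\vartheta$ of the entries. Choose a random information set of rows, of size $1$ or $2$, and let $c\in C_v$ agree with $x$ on these rows. The expected fraction of columns in which $c$ differs from $x'$ is at most $2\vartheta$. Hence $c$ differs from $x$ in an expected fraction at most $3\vartheta$ of the entries. Looking at a random information set of columns, we see that they differ in an expected fraction at most $6\vartheta$ of the rows. This proves the first claim.

For a $(k+1)$-element set $I\subseteq\{0,\dots,n_0-1\}$ let
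\[
c_I(g):=\det\Bigl(\bigl(f^{(j)}(\zeta)\,g\,\mathbf e_1\bigr)^{|K|^i}\Bigr)_{i\in I,\ 0\le j\le k},\qquad \mathbf e_1=(1,0)^{\mathsf T}.
\]
This is a $K$-linear function of $\Lambda(g)$ with values in $F$, so $c_I\in Z_k\otimes_KF$. If the first column of $g$ is $(1,\zeta^{\lfloor k/2\rfloor+1})^{\mathsf T}$, then $c_I(g)$ is a Vandermonde determinant in distinct conjugates of $\zeta$. So $c_I\neq0$. Finally, $T$ multiplies $c_I$ by $\zeta^{\sum_{i\in I}|K|^i}$, and these eigenvalues are distinct.
\end{proof}

The code $Z_0$ contains the Hadamard code $\cH:=\{g\mapsto\mathrm{Tr}_{F/K}(\xi g_{11}):\xi\in F\}$. We identify $\cH$ with $F$, so that $T$ acts on it as multiplication by $\zeta$. From now on $k:=\lfloor n_0/2\rfloor-1$.

\subsection{Register machines}

A \emph{machine} has a fixed number of \emph{data registers} with values in $Z_k$ and \emph{counters} with values in $\cH$. A line of its program is a halt instruction, a branch on whether $r=0$, or one of the assignments
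\[
r\leftarrow\text{a constant},\qquad r\leftarrow r',\qquad r\leftarrow r'+r'',\qquad r\leftarrow Tr' .
\]
The registers in an assignment are of the same kind, and $r$ does not occur on the right. No line passes control to itself. A \emph{machine state} is a line together with values of all registers. It is \emph{halting} if the run from it halts. We will need to control the runs from all states.

\begin{lemma}\label{lm:machine}
There are an integer $\ell$ with $N^{\Omega(1)}\le\ell\le Q$ and maps $r\mapsto[r]$ from $Z_k$ to $\{0,1\}^\ell$ and $u\mapsto\langle u\rangle$ back, with $[\langle u\rangle]=u$, such that the following holds. Let $\Psi(w,u)\in\{0,1\}^\ell$ be computable in logarithmic space from $w,u\in\{0,1\}^\ell$. Then there is a program, with a line $\mathtt{start}$ and a main data register $r$, such that
\begin{enumerate}
\item from every state the machine halts or reaches $\mathtt{start}$;
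\item from $\mathtt{start}$ it halts if $[r]=0$, and otherwise it reaches the state $s(\Psi(w,[r]))$.
\end{enumerate}
Here $s(u)$ is the state at $\mathtt{start}$ with $r=\langle u\rangle$ and all other registers zero. Only the constants of the program depend on $\nu$ and $w$. They and both maps can be computed in time $N^{O(1)}$.
\end{lemma}
\begin{proof}
The polynomial $X^{Q-1}-1\in\F_2[X]$ is squarefree, and its irreducible factors have degree at most $\nu$. Let $X$ act on $Z_k$ as $T$, and let $e_1,\dots,e_\ell$ be those primitive idempotents of $\F_2[X]/(X^{Q-1}-1)$ that act nontrivially. By Lemma~\ref{lm:Y}, $\ell\ge\binom{n_0}{k+1}/\nu=N^{\Omega(1)}$. Linear algebra gives $c\in Z_k$ with $e_jc\ne0$ for all $j$. Put $[r]_j=1$ exactly when $e_jr\ne0$, and put $\langle u\rangle:=\sum_ju_je_jc$.

A counter with value $\zeta^i$ stores $i$ modulo $Q-1$. Counters can be incremented and compared for equality. Between visits to $\mathtt{start}$ we use only assignments, conditionals and loops of one form: a dedicated counter is set to $1$, and is multiplied by $\zeta$ after each pass until it equals $0$ or $1$. Such code terminates from any line and any register values.

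One loop suffices to compute the predecessor, double, half or parity of a stored number. So, by the usual simulation of a tape by counters~\cite{Min}, a fixed number of counters can hold a work tape of $O(\nu)$ bits, and nested loops can simulate $Q^{O(1)}$ steps of a Turing machine.

The coefficients of a primitive idempotent are the sums $\sum_{s\in J}\zeta^{is}$, where $J$ is an orbit of doubling modulo $Q-1$. They can be listed in space $O(\nu)$. The program can therefore go through the idempotents in a fixed order, apply them to data registers by Horner's rule, and skip those that annihilate $c$. In this way it reads any bit of $[r]$, and any bit of $w$ from the constant $\langle w\rangle$. It writes a $1$ in position $j$ of the output by adding $e_jc$ to a register that was set to zero. One round initializes the other registers, halts if $[r]=0$, computes $\langle\Psi(w,[r])\rangle$, copies it to $r$, and clears the other registers.
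\end{proof}

\section{Proof of the main results}

From now on we fix a program. Constants in $O(\cdot)$ depend only on $\kappa$, $q$ and the text of the program.

\subsection{Local minimality}

A cochain $\sigma\in\cC^1$ is \emph{minimal at $v$} if $|\sigma+\delta c|\ge|\sigma|$ for all $c\in C_v$. The next lemma is a robust form of the bound on the locally minimal distance in~\cite{PK}. Compare the small-set expansion in~\cite{DHLV}.

\begin{lemma}\label{lm:exp}
The following hold in each of the complexes $\cX$, $\cY_0$ and $\cY_k$.
\begin{enumerate}
\item Every nonzero $x\in Z$ has $|x|\ge\kappa N$.
\item If $\sigma\in\cC^1$ has $|\sigma|\le\kappa N/8$ and is minimal outside a vertex set $U$, then $|\sigma|=O(|\delta\sigma|+|U|)$.
\item If $|\sigma|\le\kappa N/8$ and $\delta\sigma=0$, then $\sigma=\delta x$ for some $x$ with $|x|\le|\sigma|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be the adjacency matrix of the $1$-skeleton. The eigenvalue bound gives, for every nonnegative vector $m$,
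\begin{equation}\label{eq:spec}
\langle m,Bm\rangle\le\frac{\Delta}{N}\|m\|_1^2+4\sqrt q\,\|m\|_2^2\le\frac{\Delta}{N}\|m\|_1^2+\frac{\kappa\Delta}2\|m\|_2^2 .
\end{equation}
A nonzero matrix in $C_v$ has at least $\kappa\Delta$ nonzero rows and as many nonzero columns. So each vertex in the support of $x\in Z$ has at least $2\kappa\Delta$ neighbors in the support. Applying~\eqref{eq:spec} to the indicator of the support proves item~1.

For item~2, let $m_v$ count the nonzero edges of $\sigma$ at $v$, and let $s_v$ count the nonzero squares of $\delta\sigma$ at $v$. The horizontal and the vertical edges at $v$ define two matrices $x,x'$. If $v\notin U$, then minimality and product-expansion give $|x-x'|\ge\kappa\Delta m_v$. On a square where $x$ and $x'$ differ, either $\delta\sigma$ is nonzero, or $\sigma$ is nonzero on one of the two edges not containing $v$. Such an edge meets a neighbor $v'$ of $v$, and together with $vv'$ it determines the square. Therefore
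\[
\kappa\Delta m_v\le(Bm)_v+s_v\qquad(v\notin U).
\]
Multiply by $m_v\le2\Delta$, sum over $v$, and use~\eqref{eq:spec}:
\[
\frac{\kappa\Delta}2\|m\|_2^2\le\frac\Delta N\|m\|_1^2+O(|\delta\sigma|+|U|).
\]
Item~2 follows, because $\|m\|_2^2\ge\|m\|_1=2|\sigma|$ and $\|m\|_1\le\kappa N/4$.

By item~2, a nonzero cocycle of weight at most $\kappa N/8$ fails to be minimal at some vertex. Induction on its weight gives item~3.
\end{proof}

A \emph{test} is one of the predicates $r=\text{a constant}$, $r=r'$, $r=r'+r''$, $r=Tr'$, $r\neq0$, and $r\in\cH$, the last for $r\in Z_0$. A \emph{check} is a condition on the values at a bounded number of sites.

\begin{lemma}\label{lm:tests}
There is $c_0>0$ such that, for every $\eta>0$, each test has an explicit family of checks, with each site in boundedly many, that behaves as follows on codewords. If the test is false, at least $c_0N$ checks are violated. If it is true, none is violated, except that at most $\eta N$ may be violated for the test $r\ne0$.
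\end{lemma}
\begin{proof}
We check the equalities vertex by vertex and use Lemma~\ref{lm:exp}(1). For $r\ne0$, the check at $g$ requires $r$ to be nonzero at some neighbor of $g$ in the Cayley graph of a large Morgenstern set. A nonzero codeword is nonzero on at least $\kappa N/4$ sites, so the claim follows from~\eqref{eq:mix}.

For $r\in\cH$ we use three kinds of checks. First, we require equal values along the edges of a bounded-degree expander on each class $\{g:g_{11}=\xi\}$, as in~\cite{PY}. Second, we require $r(g)+r(gb_1)+r(gb_2)=0$, where $b_1,b_2\in G$ have first columns $(0,1)^{\mathsf T}$ and $(1,1)^{\mathsf T}$. Third, we require $r(g\diag(\alpha,\alpha^{-1}))=\alpha r(g)$ for a generator $\alpha$ of $K^\times$.

Suppose that fewer than $c_0N$ checks fail. By the first checks, $r$ is $O(c_0)$-close to a function of $g_{11}$. The pair $(g_{11},g_{12})$ is uniform on $F^2\setminus\{0\}$. So, by the second checks and the linearity test~\cite{BLR}, this function may be taken to be additive. By the third checks it is $K$-linear, since distinct additive maps differ on at least half of $F$. Thus $r$ is $O(c_0)$-close to a word of $\cH$. For small $c_0$ it equals that word, by Lemma~\ref{lm:exp}(1).
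\end{proof}

\subsection{The Hamiltonian}

\paragraph{Logical states.}
We turn the program into a finite \emph{control graph}. Each node has a set of \emph{active} registers and a set of tests on them, which includes $r\in\cH$ for each active counter $r$.
\begin{itemize}
\item Each line is a node with all registers active and no further tests.
\item An assignment to $r$ gives a path from its line to the next line through two new nodes. At the first, all registers except $r$ are active. At the second, all are active and the assignment is imposed as an equality test.
\item Each outcome of a branch gives a path to its target line through one new node, with all registers active and the test $r=0$ or $r\neq0$.
\item The halt lines are joined to a node $\bot$, with no active registers.
\end{itemize}
This graph has no triangles. Of two adjacent nodes one is \emph{smaller}, meaning that its registers and tests are among those of the other. Two nodes are \emph{far} if they are neither equal nor adjacent.

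A \emph{logical state} is a node together with codewords, in $Z_k$ or $Z_0$, for its active registers that pass its tests. Two logical states are adjacent if their nodes are adjacent and their common registers agree. The logical states at lines are the machine states, and every other logical state is adjacent to a machine state. The path of an instruction joins a machine state to its successor, and possibly to other states with the same successor. Hence a machine state is connected to $\bot$ if and only if it is halting.

\paragraph{Constants.}
We choose rational constants in the order
\[
\rho,\quad\eta,\quad\theta,\quad1/M,\quad\gamma,\quad1/|S|,\quad1/C,\quad\eps,
\]
each sufficiently small in terms of everything before it. Here $S$ is a Morgenstern set. Once $\eta$ is chosen, we fix the checks of Lemma~\ref{lm:tests} and an integer $W$ larger than the number of test checks involving any site. Once $\gamma$ is chosen, we fix a Morgenstern set $S_c$ with $\lambda(S_c)\le\gamma^2$. Finally, $N$ is large in terms of all of these.

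\paragraph{Checks and loads.}
Each site $g$ holds a node $p_g$ of the control graph. Each register is stored as an arbitrary $0$-cochain $r$ of its complex. There is also a \emph{phase register} $y\in\cC^1(\cX)$. We use three kinds of weighted checks.
\begin{itemize}
\item A \emph{control check}, of weight $M/|S_c|$, for each edge $\{g,sg\}$ with $s\in S_c$. It requires that $p_g$ and $p_{sg}$ are not far.
\item A \emph{code check}, of weight $W$, for each equation $(\delta r)_e=0$ and each equation $y_e=0$. It involves the sites at the ends of $e$.
\item The \emph{test checks} of Lemma~\ref{lm:tests}, of weight $1$.
\end{itemize}
The \emph{checks of a node $p$} are the code checks of its active registers, the checks of its tests, and, if $p\ne\bot$, the code checks of $y$. Let $L=O(W)$ bound the total weight of the code and test checks involving a site.

Every check has a variable, its \emph{owner}, that names one of its sites. A site $g$ \emph{pays} for a violated check that it owns if this is a control check or a check of $p_g$. The \emph{load} $E_g\le L+M$ is the total weight that $g$ pays for, and $E:=\sum_gE_g$.

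\paragraph{Flows.}
The \emph{network} is a regular multigraph on $G$, whose degree we denote by $d$. Its \emph{main edges} are those of the left Cayley graphs of $S_{q,1}$, $S_{q,\tau}$, $S_c$ and of the right Cayley graph of $S_{q,1}$. So each control or code check involves the two ends of a main edge. Its \emph{auxiliary edges} are those of the left and right Cayley graphs of $S$. Only a small fraction of the edges are main.

Choose a unit $\un>0$ of which $\rho$ and all the weights are integer multiples, and let $C$ be an integer. Every edge carries a \emph{flow} $f\in\un\mathbb Z\cap[-C,C]$, which changes sign when the edge is reversed. Let $\out(g)$ be the net flow out of $g$. The \emph{reserve} of $g$ is
\[
R_g:=\rho-E_g-\out(g).
\]
A \emph{configuration} assigns values to the nodes $p_g$, the registers, $y$, the owners and the flow. A site $g$ is \emph{legal} if $R_g\ge0$ and $\delta y$ vanishes on the squares at $(g,00)$.

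\paragraph{Moves and terms.}
A \emph{local change} at $g$ may alter $p_g$, the registers at the vertices of $g$, and the owners of the checks involving $g$. It may also add $\delta x$ to $y$, where $x\in\cC^0(\cX)$ is supported on the vertices of $g$. By Lemma~\ref{lm:exp}(1), such an $x$ is determined by $\delta x$. A \emph{move} at $g$ is a local change at $g$ together with any change of the flow inside the ball of radius $2$ around $g$ in the network. Its \emph{sign} is $(-1)^{\chi(x)}$, where $\chi$ is a fixed linear functional. Moves do not change $\delta y$.

Let $\cN(g)\ni g$ be the set of sites whose legality depends on a variable that a move at $g$ may alter. A move at $g$ is \emph{allowed} if all sites of $\cN(g)$ are legal both before and after it.

We store each variable in a constant number of qubits, so that every bit string denotes some value. A move may write any encoding of the new values. Let $h_g$ be the orthogonal projector onto the span of the vectors
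\begin{align*}
&|z\rangle &&\text{for configurations $z$ in which $g$ is illegal},\\
&|z\rangle-\varsigma|z'\rangle &&\text{for allowed moves $z\to z'$ at $g$ of sign $\varsigma$},
\end{align*}
and put $H:=\sum_{g\in G}h_g$. These conditions refer to boundedly many variables, and each variable is relevant to boundedly many sites. So $H$ is $\omega$-limited for a constant $\omega$. It has rational entries, acts on $\Theta(N)$ qubits, and can be computed from $\chi$ and the constants of the program in time $N^{O(1)}$.

\subsection{Proof outline}\label{sc:outline}

If all sites are legal, then $E\le\rho N$. We will see that a configuration with small $E$ decodes to a logical state, and that a move changes this state only to an adjacent one. Away from $\bot$ the cochain $y$ stays small, and then the signs are consistent. So a non-halting machine state gives a ground state.

For soundness, we fix a set $D$ of at most $\eps N$ sites whose terms are discarded. Let $D_1$ be the set of $g$ such that $\cN(g)$ meets $D$. Enlarge it by repeatedly adding a site that has more than $d/8$ network edges into the current set, and call the result $\bar D$. Then $|\bar D|\le2|D_1|$. Otherwise some stage would be a set of $2|D_1|$ sites with average internal degree at least $d/8$, contrary to~\eqref{eq:mix} for $S$. Since $\eps$ is chosen last, $|\bar D|/N$ is as small as we wish in terms of all the other constants.

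Call a configuration \emph{valid} if all sites outside $D$ are legal. A \emph{free move} is a move at a site outside $\bar D$ between valid configurations. Free moves are allowed, and their terms are not discarded. Summing the reserves shows that a valid configuration satisfies
\begin{equation}\label{eq:valid}
E\le\rho N+|D|(L+M+Cd)\le2\rho N,\qquad|\delta y|\le\Delta^2|D|\le\gamma N .
\end{equation}
Starting from any valid configuration, we use free moves to do the following.
\begin{enumerate}
\item Relax the flow until few main edges are near capacity (Lemma~\ref{lm:relax}).
\item Make local changes that pay for themselves, until $E$ is far below $\rho N$ (Lemma~\ref{lm:stable}).
\item Send the spare budget to wherever it is needed (Lemma~\ref{lm:route}), and run the machine.
\item If the machine halts, go around a cycle of sign $-1$.
\end{enumerate}

\subsection{Local descent}

For a configuration, let $\mu(p)$ be the fraction of sites with $p_g=p$, and let $\varphi(p)$ be the fraction whose node is far from $p$. Put $\Phi:=\sum_p\mu(p)\varphi(p)$. By~\eqref{eq:mix}, the violated control checks have total weight
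\begin{equation}\label{eq:control}
\tfrac12MN\bigl(\Phi\pm O(\gamma)\bigr).
\end{equation}
Also by~\eqref{eq:mix}, all but $O(\gamma N)$ sites are \emph{typical}: for every $p$, the fraction of their $S_c$-neighbors whose node is far from $p$ is within $\gamma$ of $\varphi(p)$. A node $p$ is \emph{heavy} if $\mu(p)\ge\theta$. Only $O(\theta N)$ sites are at nodes that are not heavy.

\begin{lemma}\label{lm:decode}
Suppose that $E\le2\rho N$. Then there is one heavy node, or there are two adjacent ones. Let $p$ be the smallest heavy node. At most $3\rho N/W$ code checks of $p$ are violated, and the codewords nearest to the registers active at $p$ form a logical state at $p$, called the \emph{decoded state}. If two such configurations differ by a move, their decoded states are equal or adjacent.
\end{lemma}
\begin{proof}
By~\eqref{eq:control} we have $M\Phi\le1$. As $M>4/\theta^2$, no two nodes of mass at least $\theta/2$ are far. The control graph has no triangles, so the first claim follows.

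A site at a heavy node pays for every violated check of $p$ that it owns. So at most $2\rho N/W+O(\theta N)\le3\rho N/W$ code checks of $p$ are violated, and likewise at most $3\rho N$ of its test checks. By Lemma~\ref{lm:exp}, each active register is within distance $3\rho N/W$ of a unique codeword. Replacing the registers by these codewords affects $O(\rho N)$ test checks. The codewords therefore violate $O(\rho N)<c_0N$ test checks of $p$, and they pass its tests by Lemma~\ref{lm:tests}.

After a move, $p$ still has mass at least $\theta/2$, so it is not far from the new smallest heavy node. A register changes at no more than four vertices. If it is active at both nodes, it decodes to the same codeword.
\end{proof}

Call a site $g$ \emph{improvable} if some local change at $g$ raises the load of no other site, and strictly lowers the total load of $g$ and its neighbors along main edges. The first requirement holds whenever $g$ takes over the ownership of all checks whose variables it alters, and no other owner changes.

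\begin{lemma}\label{lm:stable}
Suppose that~\eqref{eq:valid} holds and at most $\gamma N$ sites are improvable. Let $p$ be the node of the decoded state. Then
\begin{enumerate}
\item $M\Phi\le\theta^2$ and $M\varphi(p)\le\theta$;
\item only $O(\theta N)$ sites pay for a code or test check that is not a check of $p$;
\item only $O(\theta N)$ code checks of $p$ are violated.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Some node $p_0$ has $M\varphi(p_0)\le M\Phi\le1$. Suppose that $M\varphi(p')>L+2$. A typical site at $p'$ can switch to $p_0$ and take over its control checks. This saves more than $L$ on control checks and costs at most $L$ on the others. So the site is improvable, and hence $\mu(p')=O(\gamma)$.

Now let $p',p''$ be far, with $M\varphi(p')$ and $M\varphi(p'')$ both at most $L+2$. Then $\mu(p')\le\varphi(p'')\le(L+2)/M$, and the same bound holds for $\mu(p'')$. Summing over all far pairs gives
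\[
M\Phi=O(M\gamma+L^2/M)\le\theta^2 .
\]
The second bound follows from $\theta\varphi(p)\le\Phi$.

2. Let $p'$ be a second heavy node, and let a typical site at $p'$ pay for a check of $p'$ that is not a check of $p$. By switching to $p$ and taking over its control checks, it saves at least $1$ and adds at most $M(\varphi(p)+\gamma)<1$. So it is improvable. Any other site that pays for such a check is atypical or at a node that is not heavy.

3. Let $\sigma=\delta r$ for a register $r$ active at $p$, or let $\sigma=y$ if $p\ne\bot$. Then $|\sigma|\le3\rho N\le\kappa N/8$ and $|\delta\sigma|\le\gamma N$. Suppose that $\sigma$ is not minimal at a vertex $v$, and that $v$ and its neighbors in the complex belong to sites at heavy nodes. A change at $v$ that lowers $|\sigma|$ saves at least $W$ on code checks, which are paid for by these sites. It costs less than $W$ on test checks. So the site of $v$ is improvable. Hence $\sigma$ is minimal at all but $O(\theta N)$ vertices, and Lemma~\ref{lm:exp}(2) gives $|\sigma|=O(\theta N)$.
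\end{proof}

\subsection{Global transport}

An improvable site has to collect what its neighbors save, and for this its main edges need spare capacity. The next lemma provides it. Its first step is an averaging argument in the spirit of \.Zuk's spectral criterion~\cite{Zuk}.

\begin{lemma}\label{lm:relax}
Suppose that a configuration is valid and that no free move changing only the flow lowers $\sum f^2$. Then all but $\gamma N/2$ sites have $|f|\le C/2$ on all their main edges.
\end{lemma}
\begin{proof}
Here $o(1)$ denotes a quantity that can be made arbitrarily small by the choice of $|S|$, $C$, $\eps$ and $N$, with the earlier constants fixed. We divide all flows by $C$, so that they lie in $[-1,1]$, and the unit becomes $\un'=\un/C=o(1)$. Write $h(g,a)$ for the flow from $g$ to $ag$, and $v(g,b)$ for the flow from $g$ to $gb$. The labels are involutions, so $h(ag,a)=-h(g,a)$, and hence $h(\cdot,a)$ has mean zero. The same holds for $v(\cdot,b)$. By~\eqref{eq:mix}, for each fixed left label $a_0$ and right label $b_0$,
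\begin{equation}\label{eq:parallel}
\Ex_g\bigl(\Ex_{b\in S}\,h(gb,a_0)\bigr)^2=o(1),\qquad\Ex_g\bigl(\Ex_{a\in S}\,v(ag,b_0)\bigr)^2=o(1).
\end{equation}

Put $\bar h(g):=\Ex_{a\in S}\,h(g,a)$ and $\bar v(g):=\Ex_{b\in S}\,v(g,b)$. We have $\out(g)\le\rho$ outside $D$, and $\sum_g\out(g)=0$. So $\sum_g|\out(g)|\le2\rho N+2Cd|D|$ in the original units. The main edges are an $o(1)$ fraction of all edges. It follows that
\begin{equation}\label{eq:conserve}
\Ex_g|\bar h(g)+\bar v(g)|=o(1).
\end{equation}

Adding a circulation changes no reserve. So for $g\notin\bar D$, no circulation in the ball of radius $2$ around $g$ lowers $\sum f^2$ while respecting the capacities. We use this only at sites where the edges considered below are distinct. A coincidence confines $g$ to boundedly many cosets of centralizers of involutions. In all, we exclude an $o(1)$ fraction of the sites.

\emph{Step 1: $\bar h$ and $\bar v$ are small.}
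For $a,b\in S$, let $x_1,\dots,x_4$ be the flows along the cycle $g\to ag\to agb\to gb\to g$, and put $\Sigma:=\sum_{i<j}x_ix_j$. Reversing the cycle if necessary, assume that $s:=\sum_ix_i\ge0$. If $s\le2\un'$, then $\Sigma\le s^2/2=o(1)$. Otherwise, subtracting a unit along the cycle would lower $\sum f^2$, so some $x_i$ equals $-1$. The other three then have a sum $t\in[0,3]$, and $\Sigma\le t^2/3-t\le0$. Thus $\Ex\Sigma\le o(1)$.

On the other hand, the two products of opposite edges have mean $o(1)$ by~\eqref{eq:parallel}. Each of the four products of consecutive edges has mean $-\Ex\,\bar h\bar v$, which is $\Ex\,\bar h^2+o(1)$ by~\eqref{eq:conserve}. Therefore $\Ex\,\bar h^2=o(1)$, and so $\Ex\,\bar v^2=o(1)$.

\emph{Step 2: the auxiliary flows are small.}
Fix $g$, and for $a,b\in S$ put $\xi_{ab}:=v(ag,b)-h(gb,a)$. Form a bipartite digraph on two copies of $S$, with an arc $a\to b$ if $\xi_{ab}>\un'$ and an arc $b\to a$ if $\xi_{ab}<-\un'$. The arc $a\to b$ stands for the path $ag\to agb\to gb$, and $b\to a$ for the reverse path. Subtracting a unit along such a path moves $v(ag,b)$ and $h(gb,a)$ towards each other. This respects the capacities and lowers the sum of their squares. A directed cycle would therefore give an improving circulation, so the digraph is acyclic.

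Number its $2|S|$ vertices by equally spaced values $t(\cdot)\in[0,1]$ that increase along the arcs. Then
\[
\Ex_{a,b}|\xi_{ab}|\,|t(b)-t(a)|\le\Ex_{a,b}\,\xi_{ab}\bigl(t(b)-t(a)\bigr)+2\un'
\le\Ex_b|\Ex_a\xi_{ab}|+\Ex_a|\Ex_b\xi_{ab}|+2\un'.
\]
Here $\Ex_b\xi_{ab}=\bar v(ag)-\Ex_bh(gb,a)$ and $\Ex_a\xi_{ab}=\Ex_av(ag,b)-\bar h(gb)$. By Step~1 and~\eqref{eq:parallel}, the right side has mean $o(1)$ over $g$. For any $t_0>0$, only an $O(t_0)$ fraction of the pairs have $|t(b)-t(a)|\le t_0$. So $\Ex|\xi_{ab}|\le o(1)/t_0+O(t_0)$, and hence $\Ex\,\xi_{ab}^2=o(1)$.

The site $g'=agb$ is uniform and independent of $(a,b)$, and $\xi_{ab}=h(g',a)-v(g',b)$. Thus $\Ex\,\xi_{ab}^2=\Ex\,h^2+\Ex\,v^2-2\,\Ex\,\bar h\bar v$. We conclude that $\Ex\,h^2+\Ex\,v^2=o(1)$ on the auxiliary edges.

\emph{Step 3: the main flows are small.}
Let $a$ be the label of a left main edge, and let $b\in S$. We claim that
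\[
|h(g,a)-h(gb,a)|\le2|v(g,b)|+2|v(ag,b)|+2\un'.
\]
This is clear if one of the two auxiliary edges is at capacity. If neither is, a failure of the inequality would let us push a unit around the square so as to bring the two main flows closer, and this would lower $\sum f^2$. Averaging over $g$ and $b$, and using Step~2 and~\eqref{eq:parallel}, we get $\Ex_g|h(g,a)|=o(1)$. The right main edges are treated symmetrically. The number of main labels was fixed before $S$, so Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lm:route}
Suppose that a configuration is valid, $E\le\rho N/16$, and $g\notin\bar D$. Then free moves changing only the flow can make $R_g\ge L+M$. After that, any local change at $g$ that raises the load of no other site is a free move.
\end{lemma}
\begin{proof}
Let $U$ be the set of sites from which $g$ can be reached along a path that avoids $\bar D$ and has $f<C$ on every edge, in the direction of the path. If a site of $U\setminus\{g\}$ has positive reserve, we pass a unit from it to $g$, one edge at a time. These are free moves, and they raise $R_g$ by $\un$.

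Suppose that this process stops with $R_g<L+M$. Then the total reserve of $U$ is less than $L+M$. This total equals $\rho|U|-\sum_{g'\in U}E_{g'}$ plus the net flow into $U$. Every edge entering $U$ from outside $U\cup\bar D$ carries flow $C$.

If $|U|\ge N/4$, the total is at least $\rho N/4-\rho N/16-Cd|\bar D|>L+M$. If $|U|<N/4$, then by~\eqref{eq:mix} the sites of $U$ have on average at most $d/2$ edges inside $U$. Each has at most $d/8$ edges into $\bar D$. So the net inflow is at least $Cd|U|/4\ge C|U|$, and the total is at least $(C-L-M)|U|\ge L+M$. Both cases are contradictions.

The last claim holds because the load of $g$ never exceeds $L+M$.
\end{proof}

\subsection{Proof of the theorems}

We say that a configuration \emph{represents} a logical state at the node $p$ if, at all sites outside $\bar D$, we have $p_g=p$ and the active registers agree with the codewords of the state. If $p\ne\bot$, we also require $|y|\le\sqrt\theta N$.

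\begin{proposition}\label{prop:main}
\leavevmode
\begin{enumerate}
\item If the machine has a non-halting state, then $H$ is frustration-free for every $\chi$.
\item Let $\chi$ be remote, let $|D|\le\eps N$, and let $\psi\ne0$ satisfy $h_g$ for all $g\notin D$. Then $\psi$ vanishes on every configuration that represents a halting state. Moreover, there is a non-halting state $s$ such that every logical state connected to $s$ is represented by a configuration at which $|\psi|$ is maximal.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Let $s$ be a non-halting state. Let $\Omega$ be the set of configurations in which all sites are legal and whose decoded state is connected to $s$. The exact encoding of $s$, with $y=0$ and zero flow, violates no check of its node and no control check, so it lies in $\Omega$.

Let $z\in\Omega$. Its decoded node is not $\bot$, so $|y|\le3\rho N$ by Lemma~\ref{lm:decode}, and $\delta y=0$. By Lemma~\ref{lm:exp} we have $y=\delta x(z)$ with $|x(z)|\le3\rho N$, and $x(z)$ is the only preimage of weight less than $\kappa N/2$. Put
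\[
\psi:=\sum_{z\in\Omega}(-1)^{\chi(x(z))}|z\rangle .
\]
An allowed move $z\to z'$ does not change the set of illegal sites. So, by Lemma~\ref{lm:decode}, either both or neither of $z,z'$ lie in $\Omega$. If both do and the move adds $\delta x$ to $y$, then $x(z')=x(z)+x$ by uniqueness. Hence the two amplitudes differ by the sign of the move, and $\psi$ satisfies every term.

2. The vector $\psi$ is supported on valid configurations, and a free move multiplies the amplitude by its sign. We prove three claims.

\emph{(a) From every valid configuration, free moves lead to one that represents a logical state.}
Among the reachable configurations, take one that minimizes $E$ and, subject to that, minimizes $\sum f^2$. Suppose that $g\notin\bar D$ is improvable and has $|f|\le C/2$ on its main edges. Make the improving change, and at the same time let each main neighbor send to $g$ the amount by which its load falls. This amount is at most $L+M\le C/2$. No reserve decreases, so this is a free move that lowers $E$, which is impossible. By Lemma~\ref{lm:relax}, at most $\gamma N/2+|\bar D|\le\gamma N$ sites are improvable. So Lemma~\ref{lm:stable} applies.

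Let $p$ be the decoded node. By Lemmas~\ref{lm:stable}(3) and~\ref{lm:exp}(3), its active registers are within $O(\theta N)$ of their codewords, and $|y|=O(\theta N)$ if $p\ne\bot$. First set $p_g:=p$ at the sites outside $\bar D$, one at a time. Then correct the active registers at these sites, one site at a time. In each step the site takes over the checks whose variables it alters.

Throughout this process, $\Phi$ is at most the initial value of $\Phi+2\varphi(p)$. So the control checks contribute $O(\theta N)$ to $E$, by~\eqref{eq:control} and Lemma~\ref{lm:stable}(1). The set of wrong vertices only shrinks, so the checks of $p$ contribute $O(\eta+L\theta)N$. The remaining checks contribute $O(L\theta N)$ by Lemma~\ref{lm:stable}(2). Hence $E\le\rho N/16$ at all times, and Lemma~\ref{lm:route} carries out every step.

\emph{(b) If a valid configuration represents a logical state at $p\ne\bot$, then for each adjacent logical state, free moves lead to a configuration that represents it.}
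Let $p'$ be the new node. At the sites outside $\bar D$, first write the codeword of any register that is active at $p'$ but not at $p$. Then switch these sites to $p'$, one at a time.

Consider a check that is paid for during this process. Either it involves a site of $\bar D$, or it is a code check of $y$, or it is violated by exact codewords that pass its test. So
\[
E\le(L+M)|\bar D|+W\sqrt\theta N+O(\eta N)\le\rho N/16,
\]
and Lemma~\ref{lm:route} applies again.

\emph{(c) If a valid configuration $z$ represents the state at $\bot$, then $\psi(z)=0$.}
Since $\chi$ is remote, there is $x\in Z(\cX)$ with $\chi(x)=1$ that vanishes on the vertices of $\bar D$ and on their neighbors in $\cX$. For each site in the support of $x$ in turn, add to $y$ the coboundary of the restriction of $x$ to that site. Keep the owners and the flow unchanged. The affected checks involve only sites at the node $\bot$, so no load changes, and these are free moves. As $\delta x=0$, we return to $z$. The product of the signs is $-1$, so $\psi(z)=-\psi(z)$.

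A halting state is connected to $\bot$, so (b) and (c) give the first assertion of item~2. For the second, apply (a) to a configuration at which $|\psi|$ is maximal. By (b) and (c), the resulting logical state is not connected to $\bot$. So it is equal or adjacent to a non-halting machine state $s$, and (b) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pcp}]
It suffices to treat one $\PSPACE$-complete language $\cL$, so we fix a polynomial-space Turing machine that decides it. Given $w$, choose $\nu$ so that $\ell$ exceeds a suitable polynomial in $|w|$ and $N=|w|^{O(1)}$, and pad $w$ to length $\ell$. We use nonzero strings $u\in\{0,1\}^\ell$ to encode a configuration of the Turing machine together with a binary step counter that is long enough for a complete run.

Define $\Psi(w,u)$ as follows. If $u$ encodes a rejecting configuration, output $0$. Otherwise, if $u$ is malformed or its counter is full, output the initial configuration on $w$ with counter zero. In all other cases, make one step and increment the counter, leaving an accepting configuration unchanged. This can be done in logarithmic space.

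If $w\in\cL$, the orbit of the initial string is periodic and avoids $0$. If $w\notin\cL$, every orbit reaches $0$, after at most one restart. So the machine of Lemma~\ref{lm:machine} has a non-halting state if and only if $w\in\cL$.

We output its Hamiltonian $H$ for a random $\chi$. If $w\in\cL$, then $\unsat(H)=0$ by Proposition~\ref{prop:main}(1). If $w\notin\cL$ and $\chi$ is remote, then $\unsat(H)\ge\eps$ by Proposition~\ref{prop:main}(2). The functional fails to be remote with probability at most $2^{-N/4}\le2^{-|w|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:states}]
Keep the same language $\cL$. Now let $u$ encode an input $v$ of length $\ell^{\Omega(1)}$, a claimed answer $b\in\{0,1\}$, a configuration and a step counter. The map $\Psi$ ignores $w$ and advances the computation by one step. It outputs $0$ when the computation has stopped with an answer other than $b$. It outputs $1^\ell$ when the answer is $b$, when the counter is full, or when $u$ is malformed. We let $1^\ell$ be malformed, so that it is a fixed point.

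Every orbit reaches $0$ or $1^\ell$. So the non-halting machine states are exactly those that lead to $s(1^\ell)$, and they are all connected. Let $s_{v,b}$ be the state $s(u)$ for the initial string $u$ with input $v$ and claim $b$. It is non-halting exactly when $b$ is the correct answer. Our family consists of the Hamiltonians of this machine for all $\nu$, with $\chi$ remote. They are frustration-free by Proposition~\ref{prop:main}(1).

Suppose that a polynomial-size circuit prepares a state, possibly mixed, on the $n$ qubits of $H$, and that this state satisfies all terms outside a set $D$ with $|D|\le\eps N$. Measure it in the computational basis. Apply Proposition~\ref{prop:main}(2) to each vector of the mixture. For every $v$, the outcome represents $s_{v,b}$ with probability at least $2^{-n}$ if $b$ is correct, and with probability $0$ otherwise.

Take the circuit and $\bar D$ as advice. By the Solovay--Kitaev theorem, we may pass to a fixed gate set at polynomial cost, with total error at most $2^{-n}/10$. Whether the outcome represents $s_{v,b}$ can be checked in polynomial time. Postselecting on the event that it represents $s_{v,0}$ or $s_{v,1}$ gives the correct answer with probability at least $2/3$. Since $\mathsf{PostBQP}=\mathsf{PP}$~\cite{Aar}, we obtain $\cL\in\mathsf{PP}/\mathrm{poly}$.
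\end{proof}

\section*{Conclusions}

Quantum satisfiability with a constant combinatorial gap is $\PSPACE$-complete under randomized reductions. This settles the combinatorial form of the quantum PCP conjecture. It also separates that form from the original one. Unless $\PSPACE\subseteq\QMA/\mathrm{poly}$, no efficient transformation of arbitrary Hamiltonians can preserve frustration-freeness and turn a constant combinatorial gap into even an inverse polynomial energy gap. A proof of the energy version that starts from combinatorial soundness must therefore use further properties of its Hamiltonians.

Two questions about the construction remain. An explicit remote functional for the complex of Subsection~\ref{sc:lp} would make the reduction deterministic. We also do not know whether the signs can be avoided, that is, whether Theorem~\ref{th:pcp} holds for stoquastic Hamiltonians.

\end{document}
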